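\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\plog}{\log^{O(1)} n}

\begin{document}
\title{Low-Distortion Cut Skeletons and\\ Approximate Maximum Flow in Nearly $m\log n$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every fixed $\delta>0$, a $(1+\epsilon)$-approximate maximum flow and minimum cut in an undirected graph with $n$ vertices, $m$ edges and polynomially bounded capacities can be computed in expected time $O(m\,\epsilon^{-2}\log^{1+\delta}n)$. For constant $\epsilon$, the best earlier bound we know of is about $m\log^{9}n$. The algorithm rests on a structural theorem. For $K$ between $\plog$ and $m^{1/3}$, all cuts of a graph are preserved up to a factor $K^{\delta}$ by a single graph made of trees and stars attached to $O(m/K)$ terminals. This graph can be found in expected time $O(mK^{\delta}\log n)$. Ultrasparsifiers, which give the same reduction in size, lose a factor of about $K$.
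\end{abstract}

\section{Introduction}

The cost of solving a Laplacian system to constant accuracy has fallen from $m\plog$ \cite{ST04} to about $m\log n$ \cite{KMP11}, and then, in work of Jambulapati and Sidford \cite{JS21}, to $m(\log\log n)^{O(1)}$. The $\ell_\infty$ counterpart of this problem is approximate undirected maximum flow, and it has lagged behind. After the almost-linear time algorithms of \cite{She13,KLOS14}, Peng \cite{Pen16} obtained a running time of about $m\log^{41}n$. The smallest exponent we know of is about $9$ \cite{FLL25}. Jambulapati and Sidford suggested that progress on ultrasparsifiers should carry over to flows.

There are two obstacles. First, an ultrasparsifier that shrinks a graph by a factor $K$ distorts it by a factor of about $K$. An $\ell_2$ iterative method pays only the square root of the distortion, so recursion is profitable. The known $\ell_\infty$ methods pay at least the full distortion, and nothing is gained. Second, the usual alternative is to approximate all cuts by a tree. This has roughly logarithmic distortion at best, and the known constructions solve polylogarithmically many flow problems.

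We show that for cuts the distortion can be made far smaller than the reduction in size. A graph can be shrunk by a factor $K$ with distortion $K^\delta$, without solving any flow problem on the whole graph. We take $K$ to be a large power of $\log n$, so that existing algorithms become essentially free on the reduced graph. Only the $\log n$ iterations of the multiplicative weights method remain, up to a factor $\log^\delta n$.

\paragraph{Paper Organization} The rest of the introduction gives notation (Section~\ref{sec:prelim}), our results (Section~\ref{sec:results}), an overview (Section~\ref{sec:overview}) and earlier work (Section~\ref{sec:prev}). Section~\ref{sec:skeleton} constructs the reduced graph using a decomposition theorem that is proved in Section~\ref{sec:spread}. Section~\ref{sec:flow} gives the flow algorithm.

\subsection{Preliminaries}\label{sec:prelim}

\textbf{Graphs}: Graphs are undirected, have positive weights (capacities) $c_e$, and may have parallel edges. The input $G=(V,E,c)$ is connected, with $m\le n^2$ and $c_e\in[1,n^{O(1)}]$. The letter $n$ always refers to the input, and $n$ is assumed to be sufficiently large. ``With high probability'' (w.h.p.) means with probability $1-n^{-a}$ for any desired constant $a$. Arithmetic, including exponentials, has unit cost.

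\textbf{Cuts}: For $x\in\R^V$ let $\cut_G(x)=\sum_{uv\in E}c_{uv}|x_u-x_v|$. A \emph{labeling} is a $0/1$ vector. A graph $H$ with $V(H)\supseteq V$ \emph{$Q$-approximates} $G$ if every labeling $x$ of $V$ satisfies
\[
\cut_G(x)\le \min\{\cut_H(x') : x' \text{ a labeling of } V(H) \text{ extending } x\}\le Q\cdot\cut_G(x).
\]

\textbf{Flows}: A \emph{demand} is a vector $b\in\R^V$ with sum zero. A flow $f\in\R^E$ \emph{routes} $b$ if $Bf=b$, where $B$ is the signed incidence matrix. Its \emph{congestion} is $\max_e|f_e|/c_e$. By the max-flow min-cut theorem, the least congestion needed is $\opt_G(b)=\max_S b(S)/c(\partial S)$. Hence if $H$ $Q$-approximates $G$, then $\opt_H(b)\le\opt_G(b)\le Q\,\opt_H(b)$.

\textbf{Known results}: We use the following. Here $m'$ and $n'$ count the edges and vertices of a graph whose size and weights are polynomially bounded in $n$.
\begin{enumerate}
\item[(T1)] \cite{Pen16,RST14,She13}. For a connected graph, in time $m'\plog$ one can w.h.p.\ construct a matrix $R'$ with $\|R'b\|_\infty\le\opt(b)\le\beta\|R'b\|_\infty$ for all demands $b$, where $\beta=\plog$. Afterwards, in time $m'\plog$, one can apply $R'$ or its transpose, or route any demand $b$ with congestion at most $2\opt(b)$.
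\item[(T2)] \cite{FHHP11,KLP12}. In time $O(m'\log n\log\log n)+n'\plog$ one can w.h.p.\ construct a graph on the same vertices, with $n'\plog$ edges, that preserves all cuts within a factor $2$.
\item[(T3)] \cite{SW19}. In time $\phi^{-1}m'\plog$ one can w.h.p.\ partition the vertices into parts of conductance at least $\phi$, with volumes measured in the whole graph, cutting at most a $\phi\plog$ fraction of the weight.
\item[(T4)] \cite{BCK24}, extending \cite{GRST21}. Given a graph with at most $s$ edges and weights in $[1,s]$, one can deterministically compute in time $s^{1+o(1)}$ a forest that $s^{o(1)}$-approximates it.
\item[(T5)] \cite{KLPSS16}. Given $a_1,\dots,a_r>0$ with sum $\sigma$, one can construct in time $O(r\log r)$ a graph on $[r]$ with $O(r)$ edges in which every cut $S$ has weight $\Theta(\min\{a(S),\sigma-a(S)\})$.
\item[(T6)] \cite{AN12}. A spanning tree of total stretch $O(m\log n\log\log n)$ can be found in time $O(m\log n\log\log n)$.
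\item[(T7)] Matrix Chernoff bound \cite{Tro12}. Let $A_i$ be independent random positive semidefinite forms of dimension $n^{O(1)}$, and let $M$ be a fixed form with $A_i\preceq M/\log^2 n$ always. Then w.h.p.\ $\frac12\E\sum A_i-M\preceq\sum A_i\preceq2\,\E\sum A_i+M$.
\end{enumerate}

\textbf{Parameters}: Throughout, $K$ is a power of two with $\log^{C_0}n\le K\le m^{1/3}$. The absolute constant $C_0$ is chosen so that $K$ exceeds the products of polylogarithmic factors from (T1)--(T3) that arise below. We also fix a constant integer $L\ge10$ and put
\[
k=K^{2/L}.
\]
In particular, $k$ exceeds every quantity of the form $K^{o(1)}$. Hidden constants may depend on $L$.

\subsection{Our Results}\label{sec:results}

\begin{theorem}[Approximate Maximum Flow]\label{thm:main}
Fix $\delta>0$. Given $G$, a demand $b\ne0$ and $\epsilon\in(0,1]$, a randomized algorithm runs in expected time $O(m\,\epsilon^{-2}\log^{1+\delta}n)$ and w.h.p.\ returns a set $S$ and a flow that routes $b$ with congestion at most $(1+\epsilon)\,b(S)/c(\partial S)$.
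\end{theorem}

Taking $b=1_s-1_t$ gives a $(1+\epsilon)$-approximate maximum $s$--$t$ flow and minimum $s$--$t$ cut. The preconditioner behind the theorem is the following object.

\begin{definition}[Skeleton]
A \emph{$j$-skeleton} is a graph whose vertices are divided into at most $j$ \emph{terminals}, any number of \emph{star centers}, and any number of \emph{forest vertices}. Each forest vertex has one parent edge, and following parent edges leads to a terminal or a star center. Every other edge joins a terminal either to a terminal or to a star center.
\end{definition}

\begin{theorem}[Low-Distortion Skeletons]\label{thm:skeleton}
Fix $\delta>0$. In expected time $O(mK^\delta\log n)$ one can compute an $O(m/K)$-skeleton, with $O(m)$ edges and polynomially bounded weights, that w.h.p.\ $K^\delta$-approximates $G$.
\end{theorem}

The main step in its proof is the next theorem. It says that every vertex can either be placed in a small piece or be merged into one of very few classes.

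\begin{theorem}[Split or Merge]\label{thm:spread}
Let $\Gamma$ be a graph with $m'\le m$ edges, no loops or isolated vertices, weights in $[1,K^2]$, and at most $K$ edges at each vertex. Let $W$ be its total weight and $d_v$ its weighted degrees. In expected time $O(m'k^9\log n)$ one can compute a vertex set $Y$, a partition of $Y$ into \emph{classes}, and a partition of the other vertices into \emph{pieces}, such that w.h.p.:
\begin{enumerate}
\item[(a)] Each piece has at most $2K^{23}$ vertices, and the edges between different pieces have total weight at most $W/k^2$.
\item[(b)] There are $O(m'/K)$ classes. For every labeling $x$ there is a labeling $\hat x$ of $Y$, constant on each class, with $\sum_{v\in Y}d_v|x_v-\hat x_v|\le O(k^5)\,\cut_\Gamma(x)$.
\end{enumerate}
\end{theorem}

\subsection{Overview of Approach}\label{sec:overview}

\subsubsection{Skeletons}
The construction works in rounds, from heavy edges to light ones. Each round applies Theorem~\ref{thm:spread}. The classes become terminals. The pieces have size $K^{O(1)}$, so (T4) handles them with overhead and distortion $K^{o(1)}$, and we use it to contract most of their edges. A vertex whose edges lead mostly to terminals is set aside as a star center.

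We must keep the losses from multiplying over the $O(\log n)$ rounds. The loss $k^{O(1)}$ falls only on edges that later rounds no longer decompose, so it adds up and does not compound. The loss $K^{o(1)}$ on the surviving edges is cancelled by scaling their weights down. No edge is scaled more than $L$ times.

\subsubsection{Split or Merge}
Run a random walk of length about $k^5$ from each vertex. If it stays concentrated on $K^{O(1)}$ vertices, local PageRank computations find a small piece containing the vertex. Otherwise the walk meets a random set of density $1/K$ in the expected proportion. We then merge the vertex into the endpoint of a walk conditioned to end in that set. This has expected cost $O(k^5)\,\cut(x)$ for each fixed cut $x$. To handle all cuts at once we use the matrix Chernoff bound inside a very crude expander decomposition. The quality of that decomposition affects the size of the pieces, but not the distortion in part (b).

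\subsubsection{Flows}
We run multiplicative weights on the constraints given by the skeleton. We do not replace the graph on the terminals by a tree, as that would bring back polylogarithmic distortion. Instead we keep an explicit flow on it, and re-optimize that flow between steps. The many cheap inner steps touch only $(m/K)\plog$ edges.

\subsection{Previous Work}\label{sec:prev}

\paragraph{Approximate Maximum Flow:} Congestion approximators were introduced by Sherman \cite{She13}, who later reduced the dependence on $\epsilon$ to $\epsilon^{-1}$ \cite{She17}. Approximators of polylogarithmic quality are constructed in \cite{RST14,Pen16,LRW25,FLL25}. Our dependence on $\epsilon$ is quadratic, so these algorithms remain faster once $1/\epsilon$ exceeds a sufficiently large power of $\log n$. Multiplicative weights over the rows of an approximator is used in \cite{LNPS23}. Taking many cheap steps for each expensive one is in the spirit of gradient sliding \cite{Lan16}.

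\paragraph{Ultrasparsifiers and $j$-Trees:} A skeleton without star centers is a $j$-tree in the sense of M\k{a}dry \cite{Mad10}. He showed that a distribution over $O(m/K)$-trees preserves each cut up to a polylogarithmic factor in expectation. We need a single graph that preserves all cuts at once, and with distortion below $\log n$. Ultrasparsifiers \cite{ST04,KMP11,JS21} do give a single graph, but with distortion about $K$ or more. From \cite{JS21} we take the idea of avoiding the $\log n$ loss of graph decomposition by treating regions separately once they have grown to polylogarithmic size.

\paragraph{Graph Decomposition:} Contracting boundary-linked clusters is the basis of the expander hierarchy \cite{GRST21}. Our schedule for weight scales follows \cite{AKPW95}, as does \cite{JS21}. That concentrated random walks reveal small sparse cuts underlies local partitioning \cite{ST04,ACL06} and small-set expansion algorithms \cite{ABS10}. We compute PageRank values by the backward push method of \cite{ABC07}.

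\section{Low-Distortion Skeletons}\label{sec:skeleton}

In this section we prove Theorem~\ref{thm:skeleton}, assuming Theorem~\ref{thm:spread}. We then turn the skeleton into the preconditioner used in Section~\ref{sec:flow}.

\subsection{Partitioning Small Graphs}

\begin{lemma}\label{lem:linked}
There is $A=K^{o(1)}$ with the following property. Let $\Gamma'$ have $m'$ edges, $n'$ vertices, weights in $[1,K^2]$, and at most $K^{24}$ edges in each component. Let $\mu\ge0$ be a vector on its vertices. In time $(m'+n'+K^2)K^{o(1)}$ one can partition the vertices into \emph{clusters} such that:
\begin{enumerate}
\item[(a)] The edges between different clusters have total weight at most $\sum_v\mu_v$.
\item[(b)] Let $\partial_v$ be the weight of those edges at $v$. For every labeling $x$ there is a labeling $\hat x$, constant on each cluster, with $\sum_v(\mu_v+\partial_v)|x_v-\hat x_v|\le3A\,\cut_{\Gamma'}(x)$.
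\end{enumerate}
\end{lemma}

\begin{proof}
Group the components into batches of between $K^2$ and $K^{25}$ edges, where the last batch may be smaller. Applying (T4) to each batch gives a forest $T$ that $A$-approximates $\Gamma'$. Route each edge of $\Gamma'$ on its path in $T$. The load on a tree edge $t$ is at most its weight $c_t$, by the lower bound in the definition of approximation.

Root each tree and process it from the leaves upward, cutting some edges. The \emph{mass} of a node is the $\mu$-mass of the part of its subtree still attached to it, plus the weights of the cut edges hanging from that part. Cut the parent edge $t$ if this mass exceeds $2c_t$. The clusters are the resulting components, restricted to the vertices of $\Gamma'$.

If the cut edges have total weight $\gamma$, then $2\gamma\le\sum_v\mu_v+\gamma$. Every edge between different clusters is routed through a cut edge, which proves (a).

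For (b), extend $x$ optimally to $T$, and let $\hat x$ on each component be the label of its root. Move all the mass of a component to its root. This loads each uncut edge $t$ by at most $2c_t$. Writing $z_t$ for the upper end of a cut edge $t$, we get
\[
\sum_v\mu_v|x_v-\hat x_v|+\sum_{t\text{ cut}}c_t|x_{z_t}-\hat x_{z_t}|\le2\,\cut_T(x).
\]
Now take an end $v$ of an edge between different clusters, and let $z$ be the last node of its path inside the component of $v$. Then $|x_v-\hat x_v|\le|x_v-x_z|+|x_z-\hat x_z|$. The first terms, weighted by the edges, sum to at most $\cut_T(x)$. The second term vanishes if the path leaves through the root. Otherwise the path leaves through a cut edge $t$ with $z=z_t$, and such paths have total weight at most $c_t$. So the second terms are covered by the second sum in the display.
\end{proof}

\subsection{Obtaining the Skeleton}

The algorithm modifies a graph that starts as $G$. One vertex is initially a terminal and the others are \emph{free}. Edges are \emph{live} or \emph{final}, and all begin live. A live edge is \emph{inner} if both its ends are free, and is a \emph{spoke} if one end is a terminal. It becomes final as soon as both ends are terminals. Inner edges are \emph{asleep} or \emph{awake}, and all begin asleep. Loops count twice in degrees. There are two operations.

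\emph{Contracting $v$ into $u$.} Let $\omega(v)$ be the total weight of the live edge ends at $v$. Move these ends to $u$, and add a final edge $vu$ of weight $\omega(v)$. Then $v$ becomes a forest vertex with parent $u$.

\emph{Peeling $v$.} This is allowed when the spokes at $v$ weigh at least four times as much as the inner edges at $v$. Discard the loops at $v$. If $v$ has $r$ spokes, assign its inner edges greedily to the $\lceil r/2\rceil$ heaviest spokes, so that each receives at most half its own weight. This is possible if we split an inner edge into parallel edges whenever a spoke fills up. Move the end at $v$ of each assigned edge to the terminal of its spoke, and add its weight to that spoke. The $r$ old spokes become final, and $v$ becomes a star center.

Both operations consist of \emph{slides}. A slide replaces an edge $wv$ by an edge $wu$ and adds the same weight to $uv$. By the triangle inequality, a slide decreases no cut. In particular the graph stays connected.

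\medskip
\noindent\textbf{Algorithm 1.} Let $D=16A$ and $\theta_i=k^{-i}\max_ec_e$. For $i=0,1,\dots$, while a free vertex remains:
\begin{enumerate}
\item Wake every sleeping inner edge of weight at least $\theta_i$, and discard awake loops.
\item Make terminals of the ends of all inner edges that were woken in round $i-L$. Then make a terminal of every free vertex that has more than $K$ awake inner edges.
\item While some free vertex can be peeled, peel it.
\item Let $\Gamma$ be the graph of awake inner edges, with weighted degrees $d_v$. Call a vertex $v$ of $\Gamma$ \emph{idle} if its sleeping inner edges weigh more than $d_v/k^3$. Apply Theorem~\ref{thm:spread} to $\Gamma$.
\item For each class, contract its non-idle members into a new terminal.
\item Let $X$ be the set of non-idle vertices of $\Gamma$ outside $Y$. Let $\Gamma'$ be the graph on $X$ formed by the edges of $\Gamma$ that lie within a piece. For $v\in X$, let $\mu_v$ be $d_v/k^2$ plus the weight of the edges of $\Gamma$ from $v$ to idle vertices or to other pieces. Apply Lemma~\ref{lem:linked}, and contract each cluster into a new free vertex.
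\item Discard awake loops, and divide the weight of every awake inner edge by $D$.
\end{enumerate}

An inner edge that was woken $a$ rounds before round $i$ has weight in
\begin{equation}\label{eq:age}
\bigl[\theta_i(k/D)^a,\ \theta_ik^{a+1}\bigr].
\end{equation}
In step 4 we have $a<L$, so the weights of $\Gamma$ lie in $[\theta_i,\theta_iK^2]$. Both subroutines therefore apply after scaling. The inner edges are gone after $O(\log n)$ rounds, and step 3 then peels all remaining free vertices. By connectivity, each peeled vertex has at least one spoke. The output is thus a skeleton. We assume below that all calls to Theorem~\ref{thm:spread} succeed.

\begin{lemma}\label{lem:size}
The output has $O(m/K)$ terminals and $O(m)$ edges. It is computed in expected time $O(mk^9\log n)$.
\end{lemma}

\begin{proof}
Let $m_i$ and $W_i$ be the number and the weight of the awake inner edges after step 1 of round $i$. Let $S_i$ be the weight of the sleeping inner edges at that time. Then $\sum_im_i\le(L+1)m$. Also $\sum_iS_i/\theta_i\le2m$, because an edge sleeps only while its weight is below $\theta_i$.

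The classes and the high-degree vertices contribute $O(\sum_im_i/K)=O(m/K)$ terminals. It remains to count the edges that reach age $L$.

Idle vertices have total degree at most $2k^3S_i$ in $\Gamma$. Hence $\sum_v\mu_v\le4W_i/k^2+2k^3S_i$. An awake inner edge that survives the round has an idle end, or joins two pieces, or joins two clusters. Adding the newly woken edges gives
\[
W_{i+1}\le5W_i/k^2+5k^3S_i .
\]
Divide by $\theta_{i+1}=\theta_i/k$ and sum over $i$. Since $W_0\le m\theta_0$, this gives $\sum_iW_i/\theta_i=O(k^4m)$. By \eqref{eq:age}, the number of edges that reach age $L$ is $O(k^4m)\cdot D^L/K^2$. This is at most $m/K$, because $k^4\le K^{4/5}$ and $D^L=K^{o(1)}$.

Contractions create $O(\sum_im_i)$ edges. Peeling a vertex with $r$ spokes makes $r$ edges final and performs at most $\lceil r/2\rceil-1$ splits. It therefore lowers the number of live edges by at least $r/2$. No operation raises that number, so there are $O(m)$ edges in all.

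For the running time, sort the edges once, and track the ends of live edges with a union-find structure. At each free vertex keep a concatenable list of its live edges, and the total weight of each kind. A list is scanned only when its vertex is peeled, becomes a terminal, or is contracted into a terminal. Each edge end is thus scanned once. A vertex is tested for peeling when its totals change. This bookkeeping takes $O(m\log n)$ time. The two subroutines take expected time $O(m_ik^9\log n)+K^{2+o(1)}$ in round $i$, and $K\le m^{1/3}$.
\end{proof}

\begin{lemma}\label{lem:distortion}
After its weights are multiplied by $D^L$, the output $O(k^5D^L)$-approximates $G$.
\end{lemma}

\begin{proof}
For the lower bound, perform the same slides on a second copy of the weights, splitting edges in the same proportions but omitting the divisions in step 7. No cut decreases in this copy. Each live edge is divided at most $L$ times, and each final weight is a sum of live weights. So every weight in the copy is at most $D^L$ times the actual weight.

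For the upper bound, fix a labeling $x$ of $V$. We extend it to new vertices as they are created. A new terminal in step 5 receives the label $\hat x$ of its class from Theorem~\ref{thm:spread}(b). A new free vertex in step 6 receives the label $\hat x$ of its cluster from Lemma~\ref{lem:linked}(b). The \emph{cost} of an edge is its weight if its ends have different labels, and zero otherwise. Define
\[
I=\text{cost of the inner edges},\qquad \Pi=\text{cost of the final edges}+3\cdot\text{cost of the live edges}.
\]

Steps 1--3 increase neither quantity. Only peeling needs an argument. Suppose the spokes at $v$ have cost $p$. They stop being live, which lowers $\Pi$ by $3p$. They become final with cost at most $3p/2$. The cost of the moved edges rises by at most $p/2$, which raises $\Pi$ by at most $3p/2$. The moved edges are no longer inner, so $I$ does not rise.

Now consider steps 5--7 of round $i$, and let $a_i=\cut_\Gamma(x)$. At a non-idle vertex $v$ the inner edges weigh at most $2d_v$. The spokes weigh less than $8d_v$, since $v$ was not peeled. So $\omega(v)\le10d_v$, and contracting $v$ raises $\Pi$ by at most $40d_v|x_v-\hat x_v|$. As $\mu_v\ge d_v/k^2$, the total rise in $\Pi$ is
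\begin{equation}\label{eq:Pi}
O(k^5+Ak^2)\,a_i=O(k^5)\,a_i .
\end{equation}

We claim that the same steps lower $I$ by at least $a_i/2$. Edges moved in step 5 cease to be inner, so only step 6 can raise the cost of an inner edge.
\begin{itemize}
\item The surviving awake inner edges at $v\in X$ weigh at most $\mu_v+\partial_v$. By Lemma~\ref{lem:linked}(b), all surviving awake inner edges together cost at most $(1+3A)a_i$ after step 6. After step 7 they cost at most $a_i/4$.
\item The sleeping inner edges at $v\in X$ weigh at most $d_v/k^3\le\mu_v/k$. So the cost of the sleeping inner edges rises by at most $3Aa_i/k\le a_i/4$.
\end{itemize}
The awake inner edges cost $a_i$ before these steps, so the claim follows.

Initially $I\le\cut_G(x)$, and hence $\sum_ia_i\le2\,\cut_G(x)$. Initially $\Pi=3\,\cut_G(x)$, so by \eqref{eq:Pi} the output has cost $O(k^5)\,\cut_G(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:skeleton}]
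Take $L\ge18/\delta$, so that $k^9\le K^\delta$. Let $H$ be the scaled output of Algorithm~1, with every weight raised to at least $1/|E(H)|$. This adds at most $1$ to any cut, and every nonempty cut of $G$ has weight at least $1$. The theorem follows from Lemmas~\ref{lem:size} and~\ref{lem:distortion}, since $O(k^5D^L)\le k^6$.
\end{proof}

\subsection{A Two-Level Congestion Approximator}

\begin{lemma}\label{lem:approx}
Fix $\delta>0$. In expected time $O(mK^\delta\log n)$ one can construct a connected graph $C$ with $(m/K)\plog$ edges, and linear maps $R$ and $P$. The map $P$ takes demands of $G$ to demands of $C$. Both maps and their transposes can be applied in time $O(m)$. W.h.p.\ the norm
\[
N(b)=\max\{\|Rb\|_\infty,\ \opt_C(Pb)\}
\]
satisfies $N(b)\le\opt_G(b)\le Q\,N(b)$ for all demands $b$, where $Q=O(K^\delta)$.
\end{lemma}

\begin{proof}
Let $H$ be the skeleton of Theorem~\ref{thm:skeleton}. Push the demand $b$ along parent edges to the terminals and star centers. The flow on a parent edge is forced, and one row of $R$ records its signed congestion.

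Consider a star center that receives demand $\Delta$. Let its edges to distinct terminals have weights $a_1,\dots,a_r$, with sum $\sigma$. One row of $R$ records $\Delta/\sigma$, and we pass $\Delta a_j/\sigma$ to the $j$th terminal. Let $Pb$ be the resulting demand on the terminals. Form a graph from the edges of $H$ between terminals, together with the graph of (T5) for each star. Round up any weights that are negligible compared with its minimum cut, and obtain $C$ from it by (T2).

Suppose a flow routes $b$ in $H$ with congestion $\lambda$, and sends $h_j$ on the $j$th edge of a star. Then $|\Delta|\le\lambda\sigma$. The vector with entries $h_j-\Delta a_j/\sigma$ has sum zero, and its $j$th entry is at most $2\lambda a_j$ in absolute value. By the max-flow min-cut theorem it can be routed in the graph of (T5) with congestion $O(\lambda)$.

Conversely, a flow of congestion $\lambda$ in that graph has net flow $O(\lambda a_j)$ at the $j$th terminal. It can be rerouted through the center with congestion $O(\lambda)$. Hence $N(b)=\Theta(\opt_H(b))$. Rescaling $R$ and $P$ by a constant completes the proof.
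\end{proof}

\section{Splitting and Merging}\label{sec:spread}

In this section we prove Theorem~\ref{thm:spread}. The graph $\Gamma$ is as in its statement.

\subsection{A Crude Expander Decomposition}

\begin{lemma}\label{lem:crude}
In time $O(m'\log n\log\log n)$ one can partition the vertices of $\Gamma$ into \emph{parts} such that w.h.p.\ at most $m'/K$ edges join different parts, and every labeling $x$ satisfies
\[
\Var(x):=\sum_{\text{parts }U}\ \sum_{v\in U}(x_v-\bar x_U)^2\le K^{14}\,\cut_\Gamma(x).
\]
Here $\bar x_U$ is the mean of $x$ on $U$.
\end{lemma}

\begin{proof}
We may ignore the weights, as they are at least $1$. A component with fewer than $K^4$ vertices becomes a part by itself. It contributes at most $K^4$ to $\Var(x)$, and contributes only if it contains a cut edge.

Split the other components into connected groups of between $K^4$ and $2K^5$ vertices. This is done by repeatedly removing a minimal subtree with at least $K^4$ vertices from a rooted spanning tree, and joining any remainder to an adjacent group. Contract the groups, which leaves at most $2m'/K^4$ vertices. Apply (T2), and then (T3) with $\phi=K^{-2}$. This defines the remaining parts. At most $m'K^{-2}\plog\le m'/K$ edges join different parts.

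Let $x$ cut $s$ edges. Obtain $x'$ by giving the label $0$ to every group on which $x$ is not constant. There are at most $s$ such groups. So $x'$ differs from $x$ on at most $2K^5s$ vertices, and cuts $O(K^6s)$ edges. By the conductance bound, $O(K^8s)$ groups carry the minority label of $x'$ in their part. Thus $x$ is constant on each part apart from $O(K^{13}s)$ vertices in total. This number bounds $\Var(x)$.
\end{proof}

Call the ends of the edges between parts \emph{exceptional}. There are at most $2m'/K$ of them, and each will be a class by itself. For the rest of this section we delete the edges between parts, along with any vertices that become isolated. We let $d_v\in[1,K^3]$ denote degrees in the remaining graph. Only the degrees of exceptional vertices have changed.

\subsection{Covering by Small Sets}

Set $\alpha=k^{-5}$ and $\tau=K^{-20}$. Consider the random walk from $v$ that stops with probability $\alpha$ before each step. Let $p_v(w)$ be the probability that it stops at $w$. We have $\sum_wp_v(w)=1$ and, by stationarity, $\sum_vd_vp_v(w)=d_w$. Call $w$ \emph{heavy for $v$} if $p_v(w)\ge2\tau$. Call $v$ \emph{spread} if its heavy vertices have total probability less than $1/2$.

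\begin{lemma}\label{lem:cover}
In expected time $O(m'k^8\log K)$ one can sample a family of sets, each with at most $2K^{23}$ vertices, such that:
\begin{enumerate}
\item[(a)] Each vertex that is not spread lies in some set with probability at least $1-e^{-2}$.
\item[(b)] The expected total weight of the boundaries of the sets is $O(Wk^{-5/2}\log K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi=k^{-3}$. For each vertex $w$ and each power of two $\theta\in[\tau,1/2]$, select the pair $(w,\theta)$ independently with probability $\min\{1,16\theta\}$. For a selected pair, write $h(v)=p_v(w)$ and compute a vector $\tilde h\ge0$ with $h-\xi\theta\le\tilde h\le h$. Draw $t$ uniformly from $[\theta/2,\theta]$, and output the set $\{v:\tilde h(v)\ge t\}$. Its size is at most $2d_w/\theta\le2K^{23}$.

\emph{Running time.} Start from $\tilde h=0$ and $r=1_w$. While some $r(u)\ge\xi\theta$, add $\alpha r(u)$ to $\tilde h(u)$, add $(1-\alpha)r(u)c_{uv}/d_v$ to $r(v)$ for each edge $uv$, and set $r(u)=0$. This preserves the identity $h(v)=\tilde h(v)+\sum_up_v(u)r(u)$, which gives the required accuracy at termination.

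Vertex $u$ is processed at most $p_u(w)/(\alpha\xi\theta)$ times, each at a cost proportional to its number of edges. Multiply by the selection probability and sum over $w$ and $u$. The expected cost is $O(m'/(\alpha\xi))$ for each of the $O(\log K)$ values of $\theta$.

\emph{Part (a).} If $w$ is heavy for $v$, choose $\theta$ with $p_v(w)\in[2\theta,4\theta)$. The pair $(w,\theta)$ is selected with probability at least $\min\{1,4p_v(w)\}$, and its set then contains $v$. A vertex that is not spread is therefore missed with probability at most $e^{-2}$.

\emph{Part (b).} Fix $\theta$. For each $w$, let $g_w$ be $h$ clipped to $[\theta/2,\theta]$, minus $\theta/2$. With $\mathcal L$ the Laplacian and $\mathcal D$ the degree matrix, we have $(1-\alpha)\mathcal Lh+\alpha\mathcal Dh=\alpha d_w1_w$. Taking the inner product with $g_w\ge0$ gives
\[
\sum_{uv}c_{uv}\bigl(g_w(u)-g_w(v)\bigr)^2\le g_w^\top\mathcal Lh\le\alpha d_w\theta .
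\]
Let $E_w$ be the set of edges that have an end with $h\ge\theta/2$. A vertex $v$ has $p_v(w)\ge\theta/2$ for at most $2/\theta$ vertices $w$, so $\sum_wc(E_w)\le4W/\theta$. Outside $E_w$ the differences of $g_w$ vanish. By Cauchy--Schwarz,
\[
\sum_w\sum_{uv}c_{uv}|g_w(u)-g_w(v)|\le\sqrt{2W\alpha\theta\cdot4W/\theta}=O(W\sqrt\alpha).
\]
The set of a selected pair can cut only edges of $E_w$. It cuts $uv$ with probability at most $(2/\theta)(|g_w(u)-g_w(v)|+\xi\theta)$. The expected boundary weight at scale $\theta$ is therefore $O(W(\sqrt\alpha+\xi))$.
\end{proof}

\subsection{Merging Spread Vertices}

\begin{lemma}\label{lem:merge}
In time $O(m'k^5\log K)$ one can sample a set $Z$ of expected size at most $2m'/K$, and assign centers $z(v)\in Z$ to some of the vertices, such that:
\begin{enumerate}
\item[(a)] Each spread vertex receives a center with probability at least $1-1/K$.
\item[(b)] W.h.p., for every labeling $x$ there is a labeling $\hat x$ of $Z$ with
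\[
\sum_vd_v|x_v-\hat x_{z(v)}|\le O(k^5)\,\cut_\Gamma(x),
\]
where the sum is over the spread vertices that have a center.
\end{enumerate}
\end{lemma}

\begin{proof}
Put each vertex in $Z$ independently with probability $1/K$. Let $q_v(w)\le p_v(w)$ be the probability that the walk stops at $w$ after fewer than $\ell=\lceil2/\alpha\rceil$ steps. If $q_v(Z)\ge1/(6K)$, draw $z(v)$ from $q_v$ conditioned on landing in $Z$. These draws are independent once $Z$ is fixed, and
\begin{equation}\label{eq:center}
\Pr[z(v)=w\mid Z]\le6K\,p_v(w)\qquad(w\in Z).
\end{equation}

To implement this, compute for all $j<\ell$ and all $u$ the probability $h_j(u)$ that an ordinary $j$-step walk from $u$ ends in $Z$. This takes $\ell$ matrix-vector products. For a vertex $v$, choose a length $j$ with probability proportional to $(1-\alpha)^jh_j(v)$. With $j'$ steps remaining, follow an edge $uu'$ with probability proportional to $c_{uu'}h_{j'-1}(u')$. Each step takes $O(\log K)$ time using prefix sums.

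\emph{Part (a).} If $v$ is spread, then $q_v$ has mass at least $1/2-e^{-2}>1/3$ on entries smaller than $2\tau$. The portion of this mass that lies in $Z$ has mean at least $1/(3K)$ and variance at most $2\tau/K$. By Chebyshev's inequality, it is below $1/(6K)$ with probability at most $72\tau K$.

\emph{Part (b).} We work with quadratic forms in a real vector $x$. Let
\[
\mathcal E(x)=\sum_{v,w}d_vp_v(w)(x_v-x_w)^2,\qquad M(x)=\mathcal E(x)+K^{-14}\Var(x).
\]
For a labeling, a walk whose ends have different labels must cross the cut. The start measure $d$ is stationary and the expected length is at most $1/\alpha$. Together with Lemma~\ref{lem:crude} this gives
\begin{equation}\label{eq:M}
M(x)\le(2/\alpha+1)\,\cut_\Gamma(x)\qquad\text{for every labeling }x.
\end{equation}

From now on $v$ ranges over spread vertices. Let $s_v$ be $p_v$ conditioned on the vertices that are not heavy for $v$. Then $s_v\le2p_v$ and $\|s_v\|_2^2\le4\tau$. Put $y_v=\langle s_v,x\rangle$. By Jensen's inequality,
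\begin{equation}\label{eq:y}
\sum_vd_v(x_v-y_v)^2\le2\,\mathcal E(x).
\end{equation}
Let $\bar y_w$ be the mean of the $y_v$ with weights $d_vp_v(w)$, or $0$ if all these weights vanish. Define
\[
F_w(x)=\sum_vd_vp_v(w)(y_v-\bar y_w)^2 .
\]
Replacing $\bar y_w$ by $x_w$ can only increase this sum. So \eqref{eq:y} gives $\sum_wF_w\preceq6\,\mathcal E$.

The distribution $s_v$ is supported on the part $U$ containing $v$. By Cauchy--Schwarz, $(y_v-\bar x_U)^2\le4\tau\Var(x)$. The same bound holds for averages of such $y_v$. Hence, whenever $p_v(w)>0$,
\begin{equation}\label{eq:small}
(y_v-\bar y_w)^2\le16\tau\Var(x)\le16K^{-6}M(x).
\end{equation}

We now apply (T7) twice. By \eqref{eq:small} we have $KF_w\preceq16K^{-5}d_wM\preceq M/K$. So w.h.p.\ over the choice of $Z$,
\[
\sum_{w\in Z}KF_w\preceq12\,\mathcal E+M\preceq13M.
\]
Fix such a set $Z$. The forms $d_v(y_v-\bar y_{z(v)})^2$ are independent, and by \eqref{eq:small} each is at most $M/K$. By \eqref{eq:center} their expected sum is at most $78M$. So w.h.p.\ their sum is at most $157M$.

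Together with \eqref{eq:y}, this gives $\sum_vd_v(x_v-\bar y_{z(v)})^2=O(M(x))$ for all $x$ simultaneously. For a labeling $x$, let $\hat x_w$ be the point of $\{0,1\}$ nearest to $\bar y_w$. Then $|x_v-\hat x_w|\le4(x_v-\bar y_w)^2$, and \eqref{eq:M} completes the proof.
\end{proof}

\subsection{Putting it All Together}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Apply Lemma~\ref{lem:crude}. Sample $O(\log n)$ independent families from Lemma~\ref{lem:cover}, and \emph{mark} each non-exceptional vertex that is missed by at least half of them. By the Chernoff bound, w.h.p.\ every marked vertex is spread. Likewise, w.h.p.\ every other non-exceptional vertex is covered by a fresh family with probability at least $1/4$.

Next perform the following trial. Sample $O(\log K)$ fresh families. Assign each unmarked non-exceptional vertex to the first set that contains it, and let the vertices assigned to the same set form a piece. Then run Lemma~\ref{lem:merge}, and let the marked vertices with the same center form a class. Every remaining vertex is a class by itself.

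An edge between two pieces lies on the boundary of a sampled set. The expected weight of such edges is $O(Wk^{-5/2}\log^2K)\le W/(4k^2)$. A non-exceptional vertex is left over with probability at most $1/K$, so the expected number of classes is $O(m'/K)$. By Markov's inequality, the trial meets both the weight bound and the bound on the number of classes with probability at least $1/2$. We run $O(\log n)$ trials and keep one that meets them.

W.h.p.\ Lemma~\ref{lem:merge}(b) holds in every trial. Setting $\hat x_v=x_v$ on the left-over and exceptional vertices gives part (b) of the theorem. The expected time is $O(m'k^8\log^2K\log n)=O(m'k^9\log n)$.
\end{proof}

\section{Maximum Flow with Low-Distortion Skeletons}\label{sec:flow}

In this section we prove Theorem~\ref{thm:main}. Let $K=\Theta(\log^{C_0}n)$. Take $R,P,C,N,Q$ from Lemma~\ref{lem:approx}, and take $R',\beta$ from (T1) applied to $C$. Write $B_C$ for the incidence matrix of $C$. We assume these constructions succeed.

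\begin{lemma}\label{lem:mwu}
Let $b$ be a demand with $N(b)\le4$, and let $\eta\in(0,1/10]$. In time $O(m\eta^{-2}\log n)$ one can find either a set $S$ with $b(S)>c(\partial S)$, or a flow $f$ of congestion at most $1$ with $N(b-Bf)=O(\eta)$.
\end{lemma}

\begin{proof}
We maintain a vector $r$ indexed by the rows of $R$, a flow $g$ on $C$, and a demand $u$ on $C$. All three start at zero. Define
\begin{gather*}
\Psi=\sum_i\cosh r_i+\sum_{e\in C}\cosh(g_e/c_e)+\sum_j\cosh\bigl((\beta R'u)_j\bigr),\\
z=\beta R'^\top\sinh(\beta R'u),\qquad\gamma_e=\sinh(g_e/c_e)-c_e(B_C^\top z)_e .
\end{gather*}
We use the inequality $\cosh(a+t)\le\cosh a+t\sinh a+t^2\cosh a$, valid for $|t|\le1$. Repeat the following $T=\lceil\eta^{-2}\log n\rceil$ times.
\begin{enumerate}
\item While $\|\gamma\|_1>\eta\Psi$, let $\Delta_e=\frac{\eta}{2\beta^2}\,c_e\,\mathrm{sign}(\gamma_e)$, and set $g\gets g-\Delta$ and $u\gets u+B_C\Delta$.
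\item Let $y=R^\top\sinh(r)+P^\top z$. Let $f_e=c_e\,\mathrm{sign}((B^\top y)_e)$ for each edge of $G$, and let $d=b-Bf$. If $\langle y,d\rangle>0$, stop.
\item Use (T1) to route $Pd$ in $C$ by a flow $h$. Set $r\gets r+\eta Rd$ and $g\gets g+\eta h$.
\end{enumerate}

If we stop in step 2, then $\langle y,b\rangle>\cut_G(y)$. Both sides are integrals over the level sets $S=\{v:y_v>t\}$, of $b(S)$ and $c(\partial S)$ respectively. So sorting $y$ finds a set with $b(S)>c(\partial S)$.

An update in step 1 changes each argument of $\cosh$ by at most $\eta/(2\beta)$. It therefore changes $\Psi$ by at most
\[
-\frac{\eta}{2\beta^2}\|\gamma\|_1+\frac{\eta^2}{4\beta^2}\Psi\le-\frac{\eta^2}{4\beta^2}\Psi .
\]
In step 3 we have $N(d)\le N(b)+\opt_G(Bf)\le5$. So $h$ has congestion at most $10$, and each argument changes by at most $10\eta$. The first-order change in $\Psi$ is $\eta$ times
\[
\langle\sinh r,Rd\rangle+\sum_e\sinh(g_e/c_e)\frac{h_e}{c_e}
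=\langle y,d\rangle+\sum_e\gamma_e\frac{h_e}{c_e}\le10\eta\Psi .
\]
Thus step 3 multiplies $\Psi$ by at most $1+110\eta^2$. It follows that $1\le\Psi\le n^{O(1)}$ throughout, and that step 1 makes $O(\beta^2\eta^{-2}\log n)$ updates in total. Each update costs $(m/K)\plog$, which is $O(m/\beta^2)$ by the choice of $C_0$. Steps 2 and 3 cost $O(m)$ each. This proves the time bound.

Suppose we never stop. Let $\bar f$ be the average of the $T$ flows from step 2, and let $\bar d=b-B\bar f$. Step 1 does not change $B_Cg+u$, so at the end
\[
r=\eta T\,R\bar d,\qquad B_Cg+u=\eta T\,P\bar d .
\]
Every argument of $\cosh$ is $O(\log n)$ in absolute value, and $\opt_C(u)\le\beta\|R'u\|_\infty$. Hence $N(\bar d)=O(\log n)/(\eta T)=O(\eta)$, and we return $\bar f$.
\end{proof}

A very small residual demand can be routed crudely. The next lemma combines the sampling of \cite{KMP11} with the standard elimination of tree edges used in \cite{Mad10,Pen16}.

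\begin{lemma}\label{lem:finish}
In expected time $O(m\log n\log\log n)$ one can w.h.p.\ route a demand $b$ in $G$ with congestion $O(K^2)\,\opt_G(b)$.
\end{lemma}

\begin{proof}
Take the tree $T$ of (T6) for the lengths $1/c_e$, and let $\mathrm{st}_e$ be the stretch of $e$. Keep each non-tree edge with probability $p_e=\min\{1,(1+\mathrm{st}_e)/K\}$. Let $G'$ consist of $T$ and the kept edges, with their original capacities. If $p_e<1$, the Laplacian of $e$ scaled by $1/p_e$ is at most $K\mathcal L_T$. Apply (T7) with $M=K^2\mathcal L_T$. Since $1/p_e\le K$, we get $\mathcal L_G\preceq O(K^2)\mathcal L_{G'}$. Hence $\lambda:=\opt_{G'}(b)\le O(K^2)\,\opt_G(b)$.

Mark one vertex and the ends of the kept non-tree edges. Repeatedly remove unmarked leaves of $T$, pushing their demands to their neighbors. These flows are forced. Then mark the vertices of degree at least three. The expected number of marked vertices and kept non-tree edges is $O(m\log^2n/K)$.

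On each tree path between consecutive marked vertices, contract all edges except a lightest one, $e^*$. Route the contracted demand by (T1), with congestion at most $2\lambda$. This determines the flow on every other edge $e$ of the path. The vertices between $e$ and $e^*$ have total demand at most $\lambda(c_e+c_{e^*})$ in absolute value, so the flow on $e$ is at most $4\lambda c_e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:approx} with $\delta/(3C_0)$ in place of $\delta$, so that $Q=O(\log^{\delta/3}n)$. For a demand $b'$, a number $\lambda\ge N(b')/4$ and $\xi\in(0,1/2]$, let $\mathsf{Test}(b',\lambda,\xi)$ run Lemma~\ref{lem:mwu} on $b'/\lambda$, with $\eta$ a small constant times $\xi/Q$. It takes time $O(mQ^2\xi^{-2}\log n)$ and returns one of two things:
\begin{itemize}
\item a set $S$ with $b'(S)>\lambda\,c(\partial S)$; or
\item a flow $f$ of congestion at most $\lambda$ with $\opt_G(b'-Bf)\le\xi\lambda$, which shows that $\opt_G(b')\le(1+\xi)\lambda$.
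\end{itemize}

\emph{Finding the cut.} Use (T1) to compute $\nu\in[N(b),2N(b)]$. Run $\mathsf{Test}(b,\lambda,1/2)$ for $\lambda=\nu/4,\nu/2,\nu,\dots$ until it returns a flow. The first call returns a set, because $\opt_G(b)\ge\nu/2$. There are $O(\log Q)$ calls. We obtain bounds $\lambda^-<\opt_G(b)\le\lambda^+=3\lambda^-$, where $\lambda^-$ is certified by a set.

While $\lambda^+>(1+\epsilon/4)\lambda^-$, test the midpoint $\lambda$ with $\xi=(\lambda^+-\lambda^-)/(4\lambda)$. According to the outcome, set $\lambda^-=\lambda$ or $\lambda^+=(1+\xi)\lambda$. Each test shrinks the interval to at most $3/4$ of its length. The costs are therefore bounded by a geometric series with sum $O(mQ^2\epsilon^{-2}\log n)$. Let $S$ be the set that certifies the final $\lambda^-$.

\emph{Finding the flow.} The call $\mathsf{Test}(b,\lambda^+,\epsilon/8)$ must return a flow. Its residual demand $b'$ has $\opt_G(b')\le\rho:=\epsilon\lambda^+/8$. For $j=0,1,\dots$, run $\mathsf{Test}(b',2^{-j}\rho,1/2)$ on the current residual $b'$. Each of these calls must also return a flow, and these flows add congestion at most $2\rho$ in total. After $O(\log K)$ calls, Lemma~\ref{lem:finish} routes what is left with congestion at most $\rho$.

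The sum of all these flows routes $b$ with congestion at most
\[
(1+3\epsilon/8)\lambda^+\le(1+\epsilon)\lambda^-<(1+\epsilon)\,b(S)/c(\partial S).
\]
The expected time is $O(mQ^2(\epsilon^{-2}+\log\log n)\log n)=O(m\,\epsilon^{-2}\log^{1+\delta}n)$. If a randomized subroutine has failed, we keep this bound by stopping any loop that exceeds its stated number of iterations.
\end{proof}

Two questions remain open. One is whether the factor $\epsilon^{-2}$ can be replaced by $\epsilon^{-1}$. The method of \cite{She17} uses a linear approximator, whereas our norm $N$ contains a flow problem. The other is whether the last factor of $\log n$ can be removed, as \cite{JS21} did for Laplacian systems.

\end{document}
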